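\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mn}[1]{\|#1\|_{\m}}

\begin{document}
\title[A Banach-Stone Theorem for Isomorphisms]
{A Banach-Stone Theorem for Isomorphisms of Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct, in ZFC, a II$_1$ factor with nonseparable predual that is determined among all factors by its isomorphism class as a Banach space. We prove that the algebra of all bounded linear maps on this factor carries a trace. It follows that the factor is not isomorphic to its square, and that no two of its amplifications are isomorphic as Banach spaces.
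\end{abstract}
\maketitle

\section{Introduction}
Suppose that $\cl A$ and $\cl B$ are algebras of operators and that $\psi:\cl A\to\cl B$ is a bounded linear bijection. The formula $m(a_1,a_2):=\psi^{-1}(\psi(a_1)\psi(a_2))$ puts a second product on the Banach space $\cl A$, and a theorem of Banach-Stone type says how far this product can be from the first. When $\psi$ is a complete isometry, Kaneda and Paulsen \cite{KP} showed that $m(a_1,a_2)=a_1za_2$ for a quasimultiplier $z$. For factors, weaker hypotheses suffice to recover the algebra. Isometric factors are $*$-isomorphic or $*$-anti-isomorphic by Kadison's theorem \cite{Kad}, and Ricard and Roydor \cite{RR} proved that von Neumann algebras whose completely bounded Banach-Mazur distance is close enough to 1 are $*$-isomorphic.

Each of these theorems needs a bound on the distortion of $\psi$. Without one, the known results point the other way. By Milutin's theorem, the algebras $C(K)$ with $K$ an uncountable compact metric space are all isomorphic as Banach spaces. Christensen and Sinclair \cite{CS1} proved that all infinite dimensional injective factors with separable predual are completely isomorphic. Pisier \cite{Pi} proved that even the free group factors are isomorphic to $B(\ell^2)$ as Banach spaces. The predual remembers more, see \cite{HRS} and the recent papers \cite{HS} and \cite{GHZ}. But a Banach space isomorphism between von Neumann algebras need not be weak* continuous, and so these results do not distinguish the algebras themselves.

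In this paper we show that a factor can satisfy a Banach-Stone theorem with no bound on the distortion. We construct a II$_1$ factor $\M$ such that {\em every factor that is isomorphic to $\M$ as a Banach space is $*$-isomorphic to $\M$}. The isomorphism is not assumed to be completely bounded or weak* continuous. The same holds for each amplification $\M^s$, and these are pairwise non-isomorphic Banach spaces. Moreover, $\M$ is isomorphic neither to $\M\oplus\M$ nor to $M_2(\M)$. These statements are Corollary~\ref{co: square} and Theorem~\ref{th: main}. Semadeni \cite{Se} found a commutative $C^*$-algebra that is not isomorphic to its square, but we know of no earlier infinite dimensional von Neumann algebra that fails to be isomorphic, or even completely isomorphic, to its square. The predual of $\M$ is not separable, and we do not settle the separable case.

The invariant behind these results is a dimension. The maps $x\mapsto axb$ on a II$_1$ factor span an algebra with a natural trace, whose value on such a map is $\tau(a)\tau(b)$. We prove that for our factor this trace extends to the algebra of all bounded linear maps. There are two obstacles, namely the nontrivial embeddings of a factor into its amplifications and the maps that are not weak* continuous. In Sections 2 and 3 we define the extension by an invariant mean and show that bounded maps give rise to embeddings. In Section 4 we build a factor for which both obstacles disappear. Sections 5 and 6 contain the proofs of the main results.

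Several of the ideas have older sources. Averaging a map until it becomes a module map is a technique of Christensen and Sinclair \cite{CS2} for completely bounded maps. The use of the Hilbert matrix goes back to \cite{KwP}, and the splitting into row and column parts in Section 3 to \cite{LP}. The homomorphism of Section 5 is analogous to Kalton's atomic part of an operator on $L^1$ \cite{Kal}. Strong colorings were used by Shelah and Stepr\=ans \cite{SS} to produce Banach spaces with few operators. Separable factors with only trivial embeddings into their amplifications are due to Deprez and to Popa and Vaes, see \cite{PV}, where the weights of a two point space also serve as a source of rigidity.

\section{An Invariant Mean}
The purpose of this section is to define the functional that will later turn out to be a trace. Throughout, $\M$ and $\N$ are II$_1$ factors, $\tau$ is the tracial state, $\ip{x}{y}:=\tau(xy^*)$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the associated norms. We extend $\tau$ to matrices by summing over the diagonal, so that $\M^s=qM_n(\M)q$ for a projection $q$ with $\tau(q)=s$.

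We write $B(\M,\N)$ for the bounded complex linear maps and $B(\M):=B(\M,\M)$. The maps $L_a$ and $R_a$ are left and right multiplication by $a$, and $C_p:=L_pR_p$. We call $S$ {\em $L^2$-bounded} if it is also bounded for the norms $\|\cdot\|_2$. Its norm on $L^2$ is then denoted by $\|S\|_{(2)}$ and its Hilbert space adjoint by $S^\dagger$.

We need two standard facts. The first is the little Grothendieck inequality of Pisier and Haagerup \cite{Ha}. If $V$ is a bounded linear map from a $C^*$-algebra to a Hilbert space, then there are states $\varphi,\psi$ with
\begin{equation}\label{eq: gt}
\|V(x)\|^2\le\|V\|^2(\varphi(x^*x)+\psi(xx^*)).
\end{equation}
The second is that a positive functional on $\N$ is dominated on $p\N p$ by a multiple of $\tau$, for suitable projections $p$ with $\tau(p)$ arbitrarily close to 1. Indeed, one cuts the density of the normal part by a spectral projection, while the singular part vanishes on each member of an orthogonal family of projections with sum 1. Together these facts show that for every $S\in B(\N,\M)$ there are such projections $p$ for which $SC_p$ is $L^2$-bounded.

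A {\em mean} on a set $X$ is a state on $\ell^\infty(X)$. It is a weak* limit of finitely supported probability measures. Means of bounded functions with values in a dual space are taken in the weak* sense.

\begin{prop}\label{pr: triangle}
Let $K$ be a bounded function on $X\times Y$ and let $k\ge2$. Suppose that $|\sum_{j\ne l}K(x_j,y_l)/(j-l)|\le ck$ for all $x_1,\dots,x_k\in X$ and $y_1,\dots,y_k\in Y$. Then for all means $\mathfrak a$ on $X$ and $\mathfrak b$ on $Y$,
$$|\mathfrak a_x\mathfrak b_yK(x,y)-\mathfrak b_y\mathfrak a_xK(x,y)|\le ck/\sigma_k,\qquad \sigma_k:=\sum_{1\le j<l\le k}\frac1{l-j}.$$
\end{prop}
\begin{proof}
The hypothesis persists when points are replaced by finitely supported probability measures. Choose such measures $\mu_1,\nu_1,\dots,\mu_k,\nu_k$, in this order, with the $\mu_j$ approximating $\mathfrak a$ and the $\nu_l$ approximating $\mathfrak b$. We can make $K(\mu_j,\nu_l)$ as close as we like to $\mathfrak a_x\mathfrak b_yK$ for $j<l$ and to $\mathfrak b_y\mathfrak a_xK$ for $j>l$. The result follows.
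\end{proof}

Note that $k/\sigma_k\to0$. Given a unital copy of $M_n$ in $\M$ with matrix units $e_{ij}$, we write $\bb E_h$ for the average over the signed permutation matrices $h\in M_n$. For every sesquilinear form $s$ we have $\bb E_hs(h,h)=n^{-1}\sum_{i,j}s(e_{ij},e_{ij})$.

\begin{prop}\label{pr: hilbert}
Let $Q\in B(\M)$, let $M_n\subseteq\M$ with $n\ge k\ge2$, and let $v_j,z_l,w_l$, $1\le j,l\le k$, be contractions in $\M$. Then
$$\Big|\sum_{j\ne l}\frac{\bb E_h\ip{Q(v_jhz_l)}{v_jhw_l}}{j-l}\Big|\le\pi k\|Q\|+\epsilon$$
holds with $\epsilon=0$ if the $v_j$ and $z_l$ commute with $M_n$. If $Q$ is $L^2$-bounded, it holds in any case with $\epsilon=c_k\|Q\|_{(2)}n^{-1/2}$, where $c_k$ depends only on $k$.
\end{prop}
\begin{proof}
Let $a$ be the matrix with zero diagonal and entries $1/(j-l)$, so that $\|a\|\le\pi$. Let $g,g'$ be independent random signed permutation matrices. Consider the row $r:=(v_jge_{j1})_j$, the column $s:=(e_{1l}g'z_l)_l$, and
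$$Z:=\Big(\sum_jv_jge_{j1}\Big)\Big(\sum_le_{1l}g'w_l\Big).$$
By the independence of the signs, the sum to be estimated equals $n\bb E\ip{Q(ras)}{Z}$, and $\bb E\|Z\|_1\le k/n$. In the commuting case $r^*r$ and $ss^*$ are diagonal contractions, and we are done.

In general, $r^*r\le1+d$, where $d$ is the off-diagonal part of $r^*r$, and $\bb E\|d\|_2^2\le k^2/(n(n-1))$. The contraction $r_0:=r\min(1,|r|^{-1})$ satisfies
$$\|r-r_0\|_2=\|(|r|-1)_+\|_2\le\|(r^*r-1)_+\|_2\le\|d\|_2.$$
Define $s_0$ similarly. Then $r_0as_0$ contributes at most $\pi k\|Q\|$. Since $\bb E\|ras-r_0as_0\|_2=O_k(1/n)$ and $\|Z\|_2\le k^2n^{-1/2}$, the remainder contributes at most $\epsilon$.
\end{proof}

For $Q\in B(\M)$ set $f_Q(x):=\ip{Q(x)}{x}$. We call a mean $\m$ on the unitary group of $\M$ {\em invariant} provided that $\m_uf_Q(vuw)=\m f_Q$ for all $Q\in B(\M)$ and all unitaries $v,w$. Given such a mean, we set $\Tr(Q):=\m f_Q$. Because the unitaries span $\M$,
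\begin{equation}\label{eq: central}
\begin{gathered}
\Tr(L_aQ)=\Tr(QL_a),\qquad\Tr(R_aQ)=\Tr(QR_a),\\
|\Tr(L_aQ)|,\ |\Tr(R_aQ)|\le\|a\|_1\|Q\|.
\end{gathered}
\end{equation}

For the rest of this section and in Section 3 we assume that $\M$ is {\em locally McDuff}, meaning that every finite subset of $\M$ commutes with a unital copy of $M_n$, for every $n$. Choose such a copy for each finite set and each $n$, and fix a cofinal ultrafilter $\cl U$ on the directed set of these pairs. For a bounded function $f$ on the unitary group, set $f^\natural(v):=\lim_{\cl U}\bb E_hf(vh)$.

\begin{thm}\label{th: mean}
There is an invariant mean $\m$ with the following properties:
\begin{enumerate}
\item for $Q\in B(\M)$ and $\epsilon>0$ there are unitaries $v_1,\dots,v_k$ such that $|k^{-2}\sum_{j,l}f_Q^\natural(v_jv_l^*)-\Tr(Q)|<\epsilon$;
\item if $Q$ is $L^2$-bounded and $\mathfrak b$ is a mean on a bounded set of pairs $(z,w)$ in $\M$, then $\m_u\mathfrak b\ip{Q(uz)}{uw}=\mathfrak b\,\m_u\ip{Q(uz)}{uw}$;
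\item every invariant mean gives the same functional $\Tr$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{pr: hilbert}, the kernel $f_Q^\natural(vw)$ satisfies the hypothesis of Proposition~\ref{pr: triangle} with $c=\pi\|Q\|$, for every $k$. By Grothendieck's double limit criterion, $f_Q^\natural$ is weakly almost periodic on the discrete unitary group. The weakly almost periodic functions on a group have a two-sided invariant mean $\m_0$, and the constant $\m_0f$ is a uniform limit of averages of left translates of $f$, see \cite{Bu}. Extend $\m_0$ to a mean on all bounded functions and set $\m f:=\m_0f^\natural$. Since $\natural$ commutes with left and right translations, $\m$ is invariant and (1) holds.

In (2), the function $u\mapsto\ip{Q(uz)}{uw}$ and its $\mathfrak b$-mean both have the form $f_{Q'}$ with $Q'\in B(\M)$. Hence neither side changes if we replace $u$ by $uh$ and apply $\bb E_h$ for a fixed copy of $M_n$. Now apply the two propositions, letting $n\to\infty$ and then $k\to\infty$.

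If $\mathfrak b$ is another invariant mean, then (2) with $z=w$ gives $\mathfrak bf_Q=\m f_Q$ for $L^2$-bounded $Q$. For general $Q$ we pass to $QC_p$, which by \eqref{eq: central} changes each side by at most $2\tau(1-p)\|Q\|$.
\end{proof}

We fix this mean. Let $F$ be a $*$-anti-automorphism of $\M$. The images of $\m$ under $u\mapsto u^*$ and $u\mapsto F(u)$ are again invariant, since $\overline{f_Q(u^*)}$ and $f_Q(F(u))$ have the form $f_{Q'}(u)$. Thus, by (3),
\begin{equation}\label{eq: flip}
\m_uf_Q(u^*)=\Tr(Q)=\Tr(F^{-1}QF).
\end{equation}

\section{Embeddings from Linear Maps}
Here we show that a factorization through $\N$ which is detected by $\Tr$, and whose second map is suitably continuous, forces an embedding. For $T\in B(\M,\N)$ set
$$\mn{T}:=(\m_u\|T(u)\|_2^2)^{1/2},\qquad\kappa(T):=\sup\{\mn{TL_v}: v\text{ unitary}\}.$$

\begin{defn}
We call $S\in B(\N,\M)$ {\bf tame} provided that it is $L^2$-bounded and, for some constant $K$, the adjoint $J:=S^\dagger$ satisfies
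$$\m_u(\|bJ(u)\|_2^2+\|J(u)b\|_2^2)\le K^2\|b\|_2^2,\qquad b\in\N.$$
We call $V\in B(\M,\N)$ {\bf bibounded} provided that it is also bounded for the norms $\|\cdot\|_1$.
\end{defn}

For any $S$ there are projections $p$, with trace arbitrarily close to 1, for which $SC_p$ is tame. To see this, first make $S$ bounded on $L^2$ and then cut down the positive functional $x\mapsto\m_u\tau(xJ(u)J(u)^*+xJ(u)^*J(u))$. Any smaller projection works as well. A bibounded map $V$ is normal and $L^2$-bounded, and $V^\dagger$ is a tame element of $B(\N,\M)$.

Fix a tame $S$. For $T\in B(\M,\N)$ define elements of $L^2(\N)$ by
$$T_\ell(x):=\m_uT(xu)J(u)^*,\qquad T_r(x):=\m_uJ(u)^*T(xu).$$
For $y\in\N$ we have $\tau(yT(xu)J(x'u)^*)=\ip{S(yT(xu))}{x'u}$, and similarly on the other side. So \eqref{eq: central} gives
\begin{equation}\label{eq: derived}
\begin{aligned}
\m_uT(xu)J(x'u)^*&=T_\ell(xx'^*),&\tau(yT_\ell(x))&=\Tr(SL_yTL_x),\\
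\m_uJ(x'u)^*T(xu)&=T_r(xx'^*),&\tau(yT_r(x))&=\Tr(SR_yTL_x).
\end{aligned}
\end{equation}
It follows that $\|T_\ell(x)\|_1\le\|S\|\|T\|\|x\|_1$. Also $|\tau(aT_\ell(x)b)|\le K\|T\|\|x\|\|a\|_2\|b\|_2$ by tameness. Thus $T_\ell$ is bibounded, and so is $T_r$. Tameness also gives
\begin{equation}\label{eq: kappa}
\mn{T_\ell},\ \mn{T_r}\le K\kappa(T).
\end{equation}
If $T=V$ is bibounded and $S=V^\dagger$, then by \eqref{eq: derived} the maps $V_\ell:\M\to\N$ and $V_r:\M\to\N^{op}$ are completely positive.

\begin{prop}\label{pr: key}
Let $S$ be tame. There is a constant $c_S$ such that for all $T\in B(\M,\N)$ and $\delta>0$,
$$|\Tr(ST)|\le c_S\big(\delta^{1/4}\kappa(T)+\delta^{-1/2}(\mn{T_\ell}+\mn{T_r})\big).$$
\end{prop}
\begin{proof}
The function $f(x):=\|T_\ell(x)\|_2^2+\|T_r(x)\|_2^2$ is $f_Q$ for $Q=T_\ell^\dagger T_\ell+T_r^\dagger T_r$. Given $\epsilon>0$, choose $v_1,\dots,v_k$ for this $Q$ as in Theorem~\ref{th: mean}(1). Let $M_n$ be one of the chosen copies that commute with the $v_j$. Below, $o(1)$ refers to the limit along $\cl U$.

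Let $z_{ji}$ be independent and uniformly distributed on the circle, and set
$$\xi:=(kn)^{-1/2}\sum_{j\le k,\ i\le n}z_{ji}v_je_{i1},$$
so that $\bb E\xi\xi^*=1/n$. Let $\mu$ be a finitely supported probability measure on the unitary group. We write $\int$ for the average over $w=e_{1s}u$, where $s\in\{1,\dots,n\}$ is uniform and $u$ has law $\mu$. For every linear map $V$ into $L^2(\N)$,
\begin{equation}\label{eq: second}
n\bb E\int\|V(\xi w)\|_2^2=\frac1k\sum_j\bb E_h\int\|V(v_jhu)\|_2^2\,d\mu(u).
\end{equation}
For $V=J$ this is at most $\|S\|_{(2)}^2$. We choose $\mu$ to approximate $\m$ so well that for $V=T$ it is at most $\kappa(T)^2+1/n$, and so that
$$\Big\|\int T(\xi w)J(\xi w)^*-T_\ell(\xi\xi^*)\Big\|_2+\Big\|\int J(\xi w)^*T(\xi w)-T_r(\xi\xi^*)\Big\|_2\le n^{-2}$$
for all values of the $z_{ji}$. This is possible by \eqref{eq: derived} and Mazur's theorem, since only finitely many bounded $L^2$-valued functions of $u$ are involved. As $\Tr(ST)=\tau(T_\ell(1))$, we obtain
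\begin{equation}\label{eq: pairing}
\Tr(ST)=n\bb E\int\ip{T(\xi w)}{J(\xi w)}+o(1).
\end{equation}

Set $a:=\int J(\xi w)J(\xi w)^*$ and $b:=\int J(\xi w)^*J(\xi w)$, and let $q,q'$ be their spectral projections for $(\delta,\infty)$. By \eqref{eq: second}, $n\bb E\tau(q)$ and $n\bb E\tau(q')$ are at most $\|S\|_{(2)}^2/\delta$. With $y(w):=(1-q)J(\xi w)(1-q')$ we have
$$J(\xi w)=y(w)+qJ(\xi w)+J(\xi w)q'-qJ(\xi w)q',$$
and we estimate the contribution of each term to \eqref{eq: pairing}.

We have $\int yy^*\le\delta$ and $\int y^*y\le\delta$. In particular, each $y(w)$ is bounded. Applying \eqref{eq: gt} to the map $x\mapsto\xi^*S(x)\in L^2(\M)$ gives
$$\int\|y(w)\|_2^2=\int\ip{\xi^*S(y(w))}{w}\le(2\delta)^{1/2}\|S\|\|\xi\|_2\,n^{-1/2}.$$
Hence $n\bb E\int\|y\|_2^2\le(2\delta)^{1/2}\|S\|$, and the first term contributes at most $(2\delta)^{1/4}\|S\|^{1/2}\kappa(T)+o(1)$.

The next two terms contribute $n\bb E\tau(qT_\ell(\xi\xi^*)+q'T_r(\xi\xi^*))+o(1)$. Expanding $\xi\xi^*$ in the orthonormal functions $1$ and $z_{ji}\bar z_{li'}$, $(j,i)\ne(l,i')$, we find that
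$$n\bb Ef(\xi\xi^*)\le\frac{f(1)}n+\frac1{k^2}\sum_{j,l}\bb E_hf(v_jv_l^*h)\le\mn{T_\ell}^2+\mn{T_r}^2+\epsilon+o(1).$$
So these terms contribute at most
$$2\|S\|_{(2)}\delta^{-1/2}(\mn{T_\ell}^2+\mn{T_r}^2+\epsilon)^{1/2}+o(1).$$

To see that the last term contributes $o(1)$, it is enough to prove that $n\bb E\int\|qT(\xi w)q'\|_2^2\to0$. Let $p,p'$ be the spectral projections of $\bb Ea,\bb Eb$ for $[0,n^{-3/4}]$. Then $\tau(1-p)$ and $\tau(1-p')$ are $O(n^{-1/4})$. Since $T$ is bounded in the operator norm, \eqref{eq: second} lets us replace $T(\xi w)$ by $pT(\xi w)p'$. For a fixed $Y\in p\N p'$,
$$\bb E\|qYq'\|_2^2\le\delta^{-2}\bb E\tau(aYbY^*)\le2\delta^{-2}\tau((\bb Ea)Y(\bb Eb)Y^*)\le2\delta^{-2}n^{-3/2}\|Y\|_2^2.$$
The middle inequality holds because $\tau(aYbY^*)=\iint\|J(\xi w)^*YJ(\xi w')^*\|_2^2$, and $\bb E\|\sum\bar z_\iota\bar z_{\iota'}Z_{\iota\iota'}\|^2\le2\sum\|Z_{\iota\iota'}\|^2$ in a Hilbert space. The coefficients in the definition of $\xi$ form a unit vector. So by the Cauchy-Schwarz inequality,
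\begin{align*}
n\bb E\int\|qpT(\xi w)p'q'\|_2^2&\le2\delta^{-2}n^{-1/2}\sum_{j,i}\int\|T(v_je_{i1}w)\|_2^2\\
&\le2k\delta^{-2}n^{-1/2}\|T\|^2.
\end{align*}
Taking the limit along $\cl U$ and letting $\epsilon\to0$ completes the proof.
\end{proof}

We call a Hilbert $\M$-$\N$-bimodule {\em right finite} if it has finite dimension as a right $\N$-module. Such a bimodule has the form $qL^2(\N)^n$, with $\M$ acting through a unital normal $*$-homomorphism into $qM_n(\N)q$. The next result is a form of Popa's intertwining argument \cite{Po}.

\begin{prop}\label{pr: popa}
Let $\cl H$ be an $\M$-$\N$-bimodule, let $V:L^2(\N)\to\cl H$ be a bounded right $\N$-module map, and let $\Phi(x):=V^*xV\in\N$. If $\mn{\Phi}>0$, then $\cl H$ has a nonzero right finite sub-bimodule.
\end{prop}
\begin{proof}
The commutant $\cl Q$ of the right action has a canonical semifinite trace, and $e:=VV^*$ lies in $L^2(\cl Q)$. The function $f(u):=\|\Phi(u)\|_2^2=\ip{ueu^*}{e}$ is a coefficient of the representation of the unitary group of $\M$ on $L^2(\cl Q)$ by conjugation, and hence so is $f^\natural$. Since $\m_0f^\natural>0$, there is a nonzero invariant vector. A spectral projection of its absolute value is a nonzero projection of finite trace in $\M'\cap\cl Q$.
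\end{proof}

Every normal completely positive map has the above form, by the Stinespring construction.

\begin{thm}\label{th: embed}
Let $\M$ be locally McDuff, let $S\in B(\N,\M)$ be tame and let $T\in B(\M,\N)$. If $\Tr(ST)\ne0$, then $\M$ is $*$-isomorphic to a subfactor of an amplification of $\N$ or of $\N^{op}$.
\end{thm}
\begin{proof}
By Proposition~\ref{pr: key}, one of $T_\ell,T_r$ is a bibounded map $V$ with $\Tr(V^\dagger V)=\mn{V}^2>0$. Apply Proposition~\ref{pr: key} again, to $V^\dagger$ and $V$. One of the completely positive maps $V_\ell,V_r$ then satisfies the hypothesis of Proposition~\ref{pr: popa}.
\end{proof}

\section{The Construction of the Factor}
We now build a graph, attach a factor to it, and prove the two rigidity properties of this factor that we need. Let $\mathfrak c:=2^{\aleph_0}$ and $\lambda:=\mathfrak c^{++}$. Note that $(\mathfrak c^+)^{\aleph_0}=\mathfrak c^+$ and $\lambda^{\aleph_0}=\lambda$. For sets of ordinals, $a<b$ means that every element of $a$ is less than every element of $b$. We use three theorems of ZFC.
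\begin{itemize}
\item The $\Delta$-system lemma \cite{Ku}. Among any $\lambda$ countable sets there are $\lambda$ sets whose pairwise intersections are all equal to one set, the {\em root}.
\item The Erd\H{o}s-Dushnik-Miller theorem \cite{Je}. A graph on $\lambda$ vertices has an independent set of size $\lambda$ or an infinite clique.
\item Shelah's coloring principle $\mathrm{Pr}_1(\lambda,\lambda,\lambda,\aleph_1)$, which holds by the main result of \cite{Ri}, since $\lambda>\aleph_2$ is the successor of a regular cardinal. It provides a map $c:[\lambda]^2\to\lambda$ such that, for every $\gamma<\lambda$, any family of $\lambda$ pairwise disjoint countable subsets of $\lambda$ has members $a<b$ with $c\equiv\gamma$ on $a\times b$.
\end{itemize}

\begin{prop}\label{pr: color}
There is a set $\cl R\subseteq\lambda\times\lambda$ with the following property. Given $\lambda$ pairwise disjoint, nonempty, countable sets $a_\xi\subseteq\lambda$ and subsets $s_\xi,t_\xi\subseteq a_\xi$, there is an infinite set of indices, any two of which can be named $\xi,\eta$ so that $a_\xi<a_\eta$ and $\cl R\cap(a_\xi\times a_\eta)=s_\xi\times t_\eta$.
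\end{prop}
\begin{proof}
This is a standard coding of patterns by colors. Choose distinct functions $\phi_\alpha:\mathfrak c^+\to\{0,1\}$, $\alpha<\lambda$. There are $\mathfrak c^+$ triples $(D,s,t)$ with $D\subseteq\mathfrak c^+$ countable and $s,t\subseteq\{0,1\}^D$ countable, and we regard them as distinct colors. For $\beta<\alpha$, put $(\beta,\alpha)$ in $\cl R$ if $c(\beta,\alpha)$ is a triple $(D,s,t)$ with $\phi_\beta|_D\in s$ and $\phi_\alpha|_D\in t$.

For each $\xi$ choose $D$ on which the $\phi_\alpha$, $\alpha\in a_\xi$, are distinct, and let $s,t$ be the sets of restrictions that come from $s_\xi,t_\xi$. There are $\lambda$ indices with the same triple. Among any $\lambda$ of these, two are related in the required way, by the choice of $c$. Now apply the Erd\H{o}s-Dushnik-Miller theorem.
\end{proof}

Give each $\alpha<\lambda$ a label of one of two kinds, either an {\em ordinal label} $b<\lambda$ or a {\em set label} $D$, which is a countable subset of $\lambda$. Do this so that every label is used $\lambda$ times. We declare $\beta<\alpha$ to be adjacent in exactly two cases:
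\begin{itemize}
\item $\alpha$ has the set label $D$ and $\beta\in D$;
\item $\alpha$ has the ordinal label $b$, $b\le\beta$, and $(\beta,\alpha)\in\cl R$.
\end{itemize}
If $Y$ is a set of vertices with ordinal labels, let $Y_b$ be its part with label $b$. We call $Y$ {\em rich} provided that $|Y_b|=\lambda$ for $\lambda$ many $b$. When a rich set is divided into at most $\mathfrak c$ pieces, one of the pieces is rich.

\begin{prop}\label{pr: graph}
Let $Y$ be rich. Then we have the following.
\begin{enumerate}
\item For countable sets $D\subseteq I$, there are $\lambda$ pairwise non-adjacent vertices outside $I$ whose set of neighbors in $I$ is $D$.
\item Given countable sets $I_\gamma\ni\gamma$ for $\lambda$ many $\gamma$, there are such a $\gamma$ and an $\alpha\in Y\setminus I_\gamma$ whose only neighbor in $I_\gamma$ is $\gamma$.
\item Given countable sets $I_\alpha$, $\alpha\in Y$, one can enlarge them to countable sets, and find a countable set $\Omega$ and a rich set $Y'\subseteq Y$, as follows. No vertex of $Y'$ lies in $\Omega$ or has a neighbor there. For each $k$, every rich subset of $Y'$ contains a clique $\alpha_1,\dots,\alpha_k$ with partitions $I_{\alpha_j}=\Omega\sqcup\{\alpha_j\}\sqcup K_j\sqcup K'_j$ such that, for $i<j$,
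\begin{enumerate}
\item $I_{\alpha_i}\cap I_{\alpha_j}=\Omega$;
\item there are no edges between $K_i$ and $K_j$, nor between $K'_i$ and $K'_j$;
\item the only neighbor of $\alpha_j$ in $I_{\alpha_i}$ is $\alpha_i$.
\end{enumerate}
\end{enumerate}
\end{prop}
\begin{proof}
For (1), take the vertices above $I$ with set label $D$.

For (2), pass to a $\Delta$-system with root $\Omega$ and discard the $\gamma\in\Omega$. Choose $b>\sup\Omega$ with $|Y_b|=\lambda$. For $\lambda$ many $\gamma$ we can choose $\alpha_\gamma\in Y_b$ so that the sets $(I_\gamma\setminus\Omega)\cup\{\alpha_\gamma\}$ are pairwise disjoint and lie above $b$. Apply Proposition~\ref{pr: color} to these sets, with $s_\gamma=\{\gamma\}$ and $t_\gamma=\{\alpha_\gamma\}$.

For (3), enlarge $I_\alpha$ so that it contains $\alpha$ and the ordinal label of $\alpha$, and so that it includes the set label of each of its members that has one. For each $b$ with $|Y_b|=\lambda$, shrink $Y_b$ so that the $I_\alpha$, $\alpha\in Y_b$, form a $\Delta$-system, with root $\Omega_b\ni b$, and so that $Y_b$ lies above $\Omega_b$. Keep $\lambda$ values of $b$ for which the $\Omega_b$ form a $\Delta$-system with root $\Omega$, $\sup\Omega<b$, and $\sup\Omega_b<b'$ whenever $b<b'$. This defines $Y'$.

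Let $X\subseteq Y'$ be rich. Proposition~\ref{pr: color}, with empty $s_\xi$ and $t_\xi$, gives $b_1<\dots<b_k$ with $|X_{b_j}|=\lambda$ such that no pair in $\cl R$ joins two of the sets $K_j:=\Omega_{b_j}\setminus\Omega$. By induction on $\xi<\lambda$, choose $\alpha_j^\xi\in X_{b_j}$ so that all of the sets $I_{\alpha_j^\xi}\setminus\Omega_{b_j}$ are pairwise disjoint and lie above $\Omega_{b_1}\cup\dots\cup\Omega_{b_k}$. Let $a_\xi$ be their union over $j$, and let $s_\xi=t_\xi=\{\alpha_1^\xi,\dots,\alpha_k^\xi\}$. Take distinct indices $\xi_1,\dots,\xi_k$ from Proposition~\ref{pr: color}, and set $\alpha_j:=\alpha_j^{\xi_j}$ and $K'_j:=I_{\alpha_j}\setminus(\Omega_{b_j}\cup\{\alpha_j\})$. The $\alpha_j$ form a clique and (a) holds. The sets $\Omega_{b_j}$ and $I_{\alpha_j}$ include the set labels of their members, so set labels create no edges of the kind excluded in (b). Finally, (c) holds because $\Omega_{b_i}$ lies below the label $b_j$ of $\alpha_j$.
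\end{proof}

We call the cliques in (3) {\em good}.

Let $W$ be the right-angled Coxeter group of the graph, and let $W_I$ be the subgroup generated by $I\subseteq\lambda$. From now on, $\M$ is the Hecke von Neumann algebra of $W$ that is generated by self-adjoint elements $x_\alpha$, $\alpha<\lambda$, with
$$x_\alpha^2=1+x_\alpha,\qquad x_\alpha x_\beta=x_\beta x_\alpha\quad\text{for adjacent }\alpha,\beta.$$
It has a faithful normal trace $\tau$, for which the products $x_g$ over reduced words $g\in W$ form an orthonormal basis of $L^2(\M)$. Equivalently, $\M$ is a graph product of two dimensional algebras, see \cite{Ca2} and \cite{CF}. The spectrum of $x_\alpha$ is $\{(1\pm\sqrt5)/2\}$. So $\|x_\alpha\|<2$, and the two spectral projections of $x_\alpha$ have the irrational traces $(5\mp\sqrt5)/10$. The formula $F(x_g):=x_{g^{-1}}$ defines a $*$-anti-automorphism of $\M$.

Let $\M_I$ be the von Neumann subalgebra generated by the $x_\alpha$, $\alpha\in I$. The conditional expectation $E_I$ onto $\M_I$ retains the coefficients in $W_I$, and we apply it entrywise to matrices. Every element of $\M$ lies in $\M_I$ for a countable $I$.

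Suppose that $I,K_1,\dots,K_k$ are disjoint and that no edge joins two different $K_j$. On the span of the words in these letters, let $P_j$ be the projection onto the words whose first letter outside $I$ lies in $K_j$. The $P_j$ are mutually orthogonal, and
\begin{equation}\label{eq: free}
(1-P_j)z(1-P_j)=0\qquad\text{if }z\in\M_{I\cup K_j}\text{ and }E_I(z)=0.
\end{equation}
Indeed, a word in the range of $1-P_j$ is $gh$ with $g\in W_I$ and $h$ of minimal length in $W_{I\cup K_j}h$, and every word occurring in $zx_g$ has a letter in $K_j$.

It follows that if $y\in\M_I$ commutes with $x_\alpha$, where $\alpha\notin I$, then
\begin{equation}\label{eq: commutant}
y\in\M_D,\quad\text{where $D$ is the set of neighbors of $\alpha$ in $I$.}
\end{equation}
For if $z:=y-E_D(y)$, then $x_\alpha z$ and $zx_\alpha$ are equal, and they are orthogonal by \eqref{eq: free}. Consequently, $\M_Y'\cap\M=\bb C$ for every rich $Y$, and $\M$ is a II$_1$ factor. In the same way, an uncountable independent set of vertices generates a II$_1$ factor. So by Proposition~\ref{pr: graph}(1), $\M$ is locally McDuff, and Sections 2 and 3 apply to it.

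Both rigidity properties come from the following situation. Let $Y$ be rich and let $y_\alpha\in M_n(\M)$, $\alpha\in Y$, satisfy $\|y_\alpha\|\le c$. Choose countable sets with $y_\alpha\in M_n(\M_{I_\alpha})$, and take $\Omega$ and $Y'$ from Proposition~\ref{pr: graph}(3). Since $L^2(\M_\Omega)$ is separable, we may shrink $Y'$ to a rich set on which the element $y_0$ and the operator $A$ given by
$$y_0:=E_\Omega(y_\alpha),\qquad A\xi:=E_\Omega(y_\alpha\xi x_\alpha),\quad\xi\in L^2(\M_\Omega)^n,$$
do not depend on $\alpha$. The matrix entries of $A$ are the coefficients of $y_\alpha$ at the distinct words $g\alpha h^{-1}$, $g,h\in W_\Omega$. Hence $A$ is a Hilbert-Schmidt operator and $\|A\|\le\|y_\alpha\|_2$.

\begin{prop}\label{pr: test}
For every good clique $\alpha_1,\dots,\alpha_k$ in $Y'$ and every bounded linear map $S:M_n(\M)\to\M$,
$$\Big|\frac1k\sum_j\ip{S(y_{\alpha_j})}{x_{\alpha_j}}\Big|\le\|S\|\big(4\|A\|+25ck^{-1/2}\big).$$
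\end{prop}
\begin{proof}
Let $C:=\{\alpha_1,\dots,\alpha_k\}$. We first show that
\begin{equation}\label{eq: sum}
\Big\|\sum_jt_j(y_{\alpha_j}-y_0)\Big\|\le24c\sqrt k+4k\|A\|\qquad\text{if }|t_j|\le2.
\end{equation}
For mutually orthogonal projections $P_j$ and any operators $z_j$, we have
$$\Big\|\sum_jz_j\Big\|\le2\sqrt k\max_j\|z_j\|+\sum_j\|(1-P_j)z_j(1-P_j)\|.$$
Set $y_j':=E_{\Omega\cup K_j\cup\{\alpha_j\}}(y_{\alpha_j})$ and $y_j'':=E_{\Omega\cup\{\alpha_j\}}(y_{\alpha_j})$. To the differences $y_{\alpha_j}-y_j'$ we apply \eqref{eq: free} with the sets $K'_j$ and $I=\Omega\cup C\cup\bigcup K_j$. To the differences $y_j'-y_j''$ we apply it with the sets $K_j$ and $I=\Omega\cup C$. Each of these two families contributes at most $8c\sqrt k$ to \eqref{eq: sum}.

It remains to treat $z_j:=y_j''-y_0$. The group $W_{\Omega\cup C}$ is the free product of $W_\Omega$ and the finite abelian group $W_C$. Let $P_j$ be the projection onto the words whose first syllable from $W_C$ is exactly $\alpha:=\alpha_j$. The range of $1-P_j$ is $L^2(\M_\Omega)\otimes\cl H_j$, where $\cl H_j$ is spanned by the empty word and the words that begin with a syllable in $W_C\setminus\{1,\alpha\}$. We claim that
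$$(1-P_j)z_j(1-P_j)=A\otimes X_j,$$
where $X_j$ is the compression of $x_\alpha$ to $\cl H_j$. By linearity and continuity, it suffices to let a basis word $x_{g_0}x_\alpha x_{g_1}\cdots x_\alpha x_{g_d}$, with $d\ge1$ and $g_i\in W_\Omega$, act on a basis vector $x_g\otimes x_h$. The part of $x_{g_d}x_g$ that is orthogonal to 1 produces words in the range of $P_j$. The scalar part produces
$$\tau(x_{g_d}x_g)\,x_{g_0}x_\alpha\cdots x_{g_{d-1}}(x_\alpha x_h),$$
and every word in $x_\alpha x_h$ begins with a nontrivial syllable from $W_C$. For $d\ge2$ this too is in the range of $P_j$, while for $d=1$ it gives the claimed formula. This proves \eqref{eq: sum}.

For a minimal projection $e$ of the abelian algebra $\M_C$, let $\omega_e$ be the state $\tau(e\,\cdot)/\tau(e)$ on $\M$. Since $x_{\alpha_j}=\sum_e\omega_e(x_{\alpha_j})e$,
$$\sum_j\ip{S(y_{\alpha_j}-y_0)}{x_{\alpha_j}}=\sum_e\tau(e)\,\omega_e\Big(S\Big(\sum_j\omega_e(x_{\alpha_j})(y_{\alpha_j}-y_0)\Big)\Big),$$
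which we estimate by \eqref{eq: sum}. Finally, $|\sum_j\ip{S(y_0)}{x_{\alpha_j}}|\le c\sqrt k\|S\|$ by orthonormality.
\end{proof}

The first application disposes of the maps that are not weak* continuous.

\begin{thm}\label{th: small}
For all $S,T\in B(\M)$,
$$|\Tr(ST)|\le8\|S\|\sup\{\|T(x)\|_2:\|x\|\le1\}.$$
\end{thm}
\begin{proof}
Let $\rho$ be the supremum. By \eqref{eq: central}, we may replace $T$ by $TC_p$ and so assume that $Q:=ST$ is $L^2$-bounded. Given unitaries $v_1,\dots,v_n$, let $y_\alpha$ be the diagonal matrix with entries $T(v_ix_\alpha)$. Then $A$ is block diagonal, and $\|A\|\le2\rho$. Apply Proposition~\ref{pr: test} to the maps $y\mapsto v_i^*S(y_{ii})$. We obtain arbitrarily large cliques on which the average of $f_Q(v_ix_\alpha)$ has modulus at most $8\|S\|\rho+o(1)$, for every $i$. The average of $x_\alpha$ over a clique of size $k$ has 2-norm $k^{-1/2}$.

Passing to a limit over larger and larger finite sets of unitaries, we find a mean $\mathfrak b$ on $\lambda$ with $\mathfrak b_\alpha x_\alpha=0$ and $|\mathfrak b_\alpha f_Q(vx_\alpha)|\le8\|S\|\rho$ for every unitary $v$. By Theorem~\ref{th: mean}(2) and \eqref{eq: central},
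$$\m_v\mathfrak b_\alpha f_Q(vx_\alpha)=\mathfrak b_\alpha\Tr(R_{x_\alpha}QR_{x_\alpha})=\mathfrak b_\alpha\Tr(QR_{1+x_\alpha})=\Tr(Q),$$
and the result follows.
\end{proof}

The second application disposes of the self-embeddings.

\begin{thm}\label{th: rigid}
Every right finite $\M$-$\M$-bimodule is a finite direct sum of copies of $L^2(\M)$.
\end{thm}
\begin{proof}
Let the bimodule be given by a unital normal $*$-homomorphism $\theta:\M\to qM_n(\M)q$. For rich $Y$, set
$$\cl W_Y:=\{w\in L^2(\M)^n:\theta(x)w=wx\text{ for all }x\in\M_Y\}.$$
Since $\M_Y'\cap\M=\bb C$, the product $w^*w'$ is a scalar for $w,w'\in\cl W_Y$. Hence an orthonormal basis of $\cl W_Y$ consists of columns over $\M$ that are isometries with orthogonal ranges, and $m:=\dim\cl W_Y\le n$. Choose $Y$ with $m$ maximal, and let $U$ be the $n\times m$ isometry formed by such a basis. The projection $q':=q-UU^*$ commutes with $\theta(\M_Y)$. We claim that $q'=0$.

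If not, set $y_\alpha:=q'\theta(x_\alpha)$ and take $\Omega,Y',y_0,A$ as above. Any sequence of distinct $x_\alpha$ tends to 0 weak*, so $y_0=0$. Because $\M_Y$ is a factor, $q'\theta$ is injective on it. Composing its inverse with a conditional expectation gives a contraction $S$ with $S(y_\alpha)=x_\alpha$. By Proposition~\ref{pr: test}, $A\ne0$. As $A$ is compact and self-adjoint, it has an eigenvector $w$ with an eigenvalue $t\ne0$.

Let $\alpha,\beta$ be a good clique of size two in $Y'$. For $\eta\in\M_{I_\alpha}$ write $\eta_0:=E_\Omega(\eta)$ and $\eta_1:=E_\Omega(\eta x_\alpha)$. Then for $\zeta,\eta\in\M_{I_\alpha}$,
$$E_{I_\beta}(\zeta x_\beta\eta^*)=\zeta_0x_\beta\eta_0^*+\zeta_1x_\beta\eta_1^*.$$
To check this, take $\zeta=x_gx_\alpha^i$ and $\eta=x_hx_\alpha^j$, where $i,j\in\{0,1\}$ and no reduced expression of $g$ or $h$ ends in $\alpha$. By property (c), the words $g\beta h^{-1}$ and $g\alpha\beta h^{-1}$ are reduced. So both sides equal $\delta_{ij}x_gx_\beta x_h^*$ if $g,h\in W_\Omega$, and both vanish otherwise. Pairing with the entries of $y_\beta$, we obtain
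$$E_{I_\alpha}(y_\beta\eta x_\beta)=A\eta_0+(A\eta_1)x_\alpha,\qquad\eta\in(\M_{I_\alpha})^n.$$
For $\xi\in(\M_\Omega)^n$, apply this to $\eta=\xi$ and to $\eta=y_\alpha\xi$. Since $y_\alpha$ and $y_\beta$ commute and $y_0=0$,
$$y_\alpha A\xi=E_{I_\alpha}(y_\alpha y_\beta\xi x_\beta)=E_{I_\alpha}(y_\beta y_\alpha\xi x_\beta)=(A^2\xi)x_\alpha.$$
By continuity, $y_\alpha w=twx_\alpha$. In particular, $q'w=w$. The relation $y_\alpha^2=q'+y_\alpha$ now gives $t^2w(1+x_\alpha)=w(1+tx_\alpha)$, and so $t=1$. Thus $\theta(x_\alpha)w=wx_\alpha$. The set of $\alpha\in Y'$ for which this equation fails contains no good clique of size two, and hence is not rich. Its complement $X$ in $Y'$ is rich, and $\cl W_X$ contains both $\cl W_Y$ and the vector $w\perp\cl W_Y$. This contradicts the maximality of $m$ and proves the claim.

Conjugating by $U$, we may assume that $\theta:\M\to M_m\otimes\M$ is unital and that $X:=\{\gamma:\theta(x_\gamma)=1\otimes x_\gamma\}$ contains $Y$. For each $\gamma<\lambda$, choose anew a countable set $I_\gamma\ni\gamma$ with $\theta(x_\gamma)\in M_m\otimes\M_{I_\gamma}$. Suppose that some $\alpha\in X\setminus I_\gamma$ has $\gamma$ as its only neighbor in $I_\gamma$. By \eqref{eq: commutant}, $\theta(x_\gamma)\in M_m\otimes\M_{\{\gamma\}}$. So for a minimal spectral projection $p$ of $x_\gamma$, there are projections $e,e'\in M_m$ with $\theta(p)=e\otimes p+e'\otimes(1-p)$. Taking traces,
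$$m\tau(p)=\tau(p)\operatorname{rank}e+(1-\tau(p))\operatorname{rank}e'.$$
Since $\tau(p)$ is irrational, $e'=0$ and $e=1$, that is, $\gamma\in X$. By Proposition~\ref{pr: graph}(2), it follows that fewer than $\lambda$ vertices lie outside $X$. Then by Proposition~\ref{pr: graph}(1), none do.
\end{proof}

\section{A Trace on $B(\M)$}
In this section we combine the preceding results to prove that $\Tr$ is a trace. Let $\cl E\subseteq B(\M)$ be the span of the maps $L_aR_b$ and $L_aR_bF$. With the involution $\dagger$, it is a $*$-algebra that is spanned by its unitaries. By \eqref{eq: central} and \eqref{eq: flip},
$$\Tr(GQ)=\Tr(QG),\qquad G\in\cl E,\ Q\in B(\M).$$
Also $\Tr(G^\dagger G)=\mn{G}^2=\kappa(G)^2$. Thus $\Tr$ is a tracial state on $\cl E$, and the GNS construction produces a tracial von Neumann algebra $(\cl P,\tau_{\cl P})$.

We identify $L^2(\cl P)$ with the closure of $\cl E$ in the Hilbert space obtained from $(B(\M),\mn{\cdot})$ by separation and completion. For $Q\in B(\M)$, let $\widehat Q$ be the orthogonal projection of $Q$ onto $L^2(\cl P)$. It is characterized by
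$$\tau_{\cl P}(G\widehat Q)=\Tr(GQ),\qquad G\in\cl E.$$
In particular, $\widehat{GQ}=G\widehat Q$ and $\widehat{QG}=\widehat QG$.

\begin{prop}\label{pr: coefficients}
Let $S\in B(\M)$ be tame and let $a,b\in\M$. Define $b'\in\M$ by $\tau(b'x)=\Tr(SL_bR_x)$, $x\in\M$. Then for every $T\in B(\M)$,
$$\Tr(L_aR_bT_\ell)=\Tr(L_aR_{b'}T),\qquad\Tr(L_aR_bFT_\ell)=0.$$
\end{prop}
\begin{proof}
The element $b'$ exists by \eqref{eq: central}. By \eqref{eq: derived} and \eqref{eq: central},
$$\Tr(L_aR_bT_\ell)=\m_v\tau(bv^*aT_\ell(v))=\m_v\m_u\ip{SL_b(v^*aT(u))}{v^*u}.$$
By \eqref{eq: flip} we may replace $v^*$ by $v$, and by Theorem~\ref{th: mean}(2) we may then exchange the two means. This yields
$$\m_u\Tr(R_{u^*}SL_bR_{aT(u)})=\m_u\tau(b'u^*aT(u))=\Tr(L_aR_{b'}T).$$

For the second equation, let $\bar x:=F(x)^*$, which is a multiplicative function of $x$. The number in question is $\m_v\tau(F(b)T_\ell(v)F(a)\bar v)$. Replace $v$ by $vgh$, where $g,h$ are independent signed permutation matrices in a copy of $M_n$. By \eqref{eq: derived}, we obtain $\m_v\m_u\bb E_g\bb E_h\tau(X(g)Y(h)\bar g\bar h)$, where
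$$X(g):=F(b)T(vgu),\qquad Y(h):=J(h^*u)^*F(a)\bar v.$$
These are linear in $g$ and in $h$, and uniformly bounded in $L^2$. The inner average equals $n^{-2}\sum_{i,j,l}\tau(X(e_{ij})Y(e_{jl})\bar e_{il})$. Its modulus is at most
\begin{multline*}
n^{-2}\Big(\sum_{i,j,l}\|\bar e_{ll}X(e_{ij})\|_2^2\Big)^{1/2}\Big(\sum_{i,j,l}\|Y(e_{jl})\bar e_{ii}\|_2^2\Big)^{1/2}\\
=n^{-1}\big(\bb E_g\|X(g)\|_2^2\big)^{1/2}\big(\bb E_h\|Y(h)\|_2^2\big)^{1/2}.
\end{multline*}
Now let $n\to\infty$.
\end{proof}

\begin{thm}\label{th: trace}
For all $S,T\in B(\M)$ we have $\widehat{ST}=\widehat S\,\widehat T$ in $L^1(\cl P)$. In particular, $\Tr(ST)=\Tr(TS)$.
\end{thm}
\begin{proof}
It suffices to prove that
\begin{equation}\label{eq: parseval}
\Tr(ST)=\tau_{\cl P}(\widehat S\,\widehat T),
\end{equation}
since we may then replace $S$ by $GS$ for $G\in\cl E$.

We first observe that every normal completely positive map $\Phi(x)=V^*xV$ on $\M$ lies in $L^2(\cl P)$. Write its bimodule as $\cl H_0\oplus\cl H_1$, where $\cl H_0$ is a maximal direct sum of copies of $L^2(\M)$, and write $\Phi=\Phi_0+\Phi_1$ accordingly. By Theorem~\ref{th: rigid} and Proposition~\ref{pr: popa}, $\mn{\Phi_1}=0$. We have $\Phi_0(x)=\sum_ia_i^*xa_i$ with $\sum_ia_i^*a_i$ bounded, and this series converges in $\|\cdot\|_2$ uniformly on the unitary group. This proves the observation.

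Next we show that \eqref{eq: parseval} holds if $S$ is tame and
\begin{equation}\label{eq: condition}
D_\ell,\ D_r\in L^2(\cl P)\quad\text{for all }D\in T+\cl E.
\end{equation}
Choose $G_k\in\cl E$ converging to $\widehat T$ and set $D_k:=T-G_k$. Then $\kappa(D_k)$ is bounded and $\widehat{D_k}\to0$. By \eqref{eq: kappa}, the maps $(D_k)_\ell$ form a Cauchy sequence in $L^2(\cl P)$. By Proposition~\ref{pr: coefficients}, the limit is orthogonal to $\cl E$, and so $\mn{(D_k)_\ell}\to0$. The map $F(D_k)_r$ is $(FD_k)_\ell$, formed with the tame map $SF$ in place of $S$. Hence $\mn{(D_k)_r}\to0$ as well. Proposition~\ref{pr: key} now gives $\Tr(SD_k)\to0$. Therefore,
$$\Tr(ST)=\lim_k\Tr(SG_k)=\lim_k\tau_{\cl P}(\widehat SG_k)=\tau_{\cl P}(\widehat S\,\widehat T).$$

Let $T$ be bibounded and let $S=T^\dagger$. Every $D\in T+\cl E$ is bibounded. By polarization, $D_\ell(x)=\m_uD(xu)T(u)^*$ is a linear combination of normal completely positive maps, and so is $FD_r$. Thus \eqref{eq: condition} holds, and
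$$\mn{T}^2=\Tr(T^\dagger T)=\lim_k\m_u\ip{G_k(u)}{T(u)}=\mn{\widehat T}^2.$$
So every bibounded map lies in $L^2(\cl P)$. Since $D_\ell$ and $D_r$ are always bibounded, \eqref{eq: condition} and \eqref{eq: parseval} hold for every tame $S$ and every $T$.

Finally, let $S$ be arbitrary, and choose projections $p$ with $\tau(p)\to1$ for which $SC_p$ is tame. Then $\Tr(SC_pT)=\tau_{\cl P}(\widehat SC_p\widehat T)$. The right side tends to $\tau_{\cl P}(\widehat S\,\widehat T)$, because the $C_p$ are projections in $\cl P$ whose traces tend to 1. The left side tends to $\Tr(ST)$, because Theorem~\ref{th: small} gives
$$|\Tr(S(1-C_p)T)|\le16\|S\|\|T\|\|1-p\|_2.$$
This completes the proof.
\end{proof}

\section{A Banach-Stone Theorem for Isomorphisms}
We now use the trace to recover the factor from its Banach space. In this section, {\em isomorphic} without further qualification means isomorphic as complex Banach spaces.

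\begin{defn}
Let $X$ be a Banach space that is isomorphic to the range of a bounded idempotent $P=(P_{ij})$ on a finite direct sum of copies of $\M$. We set $d(X):=\sum_i\Tr(P_{ii})$ and call this the {\bf dimension of $X$}.
\end{defn}

\begin{prop}\label{pr: dimension}
The number $d(X)$ depends only on the isomorphism class of $X$. We have $d(X\oplus Y)=d(X)+d(Y)$, $d(X)\ge0$, and $d(\M^s)=s^2$.
\end{prop}
\begin{proof}
Idempotents with isomorphic ranges have the form $UV$ and $VU$. So $d$ is well defined by Theorem~\ref{th: trace}, and it is clearly additive. By the same theorem, $e:=(\widehat{P_{ij}})$ is an integrable idempotent affiliated with a matrix algebra over $\cl P$. Its range projection $l$ satisfies $le=e$ and $el=l$, and so $d(X)=\tau_{\cl P}(e)=\tau_{\cl P}(l)\ge0$. Finally, the diagonal entries of the idempotent $x\mapsto qxq$ on $M_n(\M)$ are the maps $L_{q_{ii}}R_{q_{jj}}$. The form $\Tr(L_aR_b)$ is a bounded trace in each variable, and hence equals $\tau(a)\tau(b)$. Thus, $d(qM_n(\M)q)=\tau(q)^2$.
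\end{proof}

\begin{cor}\label{co: square}
The Banach spaces $\M^s$, $s>0$, are pairwise non-isomorphic, and none of them is isomorphic to its square.
\end{cor}

\begin{thm}\label{th: main}
Let $s>0$ and let $\N$ be a factor of any type. If $\N$ is isomorphic to $\M^s$ as a Banach space, then $\N$ is $*$-isomorphic to $\M^s$.
\end{thm}
\begin{proof}
A properly infinite factor is isomorphic to its square, and $\N$ is infinite dimensional. So $\N$ is of type II$_1$, by Corollary~\ref{co: square}.

There are finitely many maps $T_i\in B(\M,\N)$ and $S_i\in B(\N,\M)$ with $\sum_iT_iS_i=\mathrm{id}_{\N}$. The functional $Q\mapsto\sum_i\Tr(S_iQT_i)$ is a bounded trace on $B(\N)$, and its value at the identity is $d(\N)=s^2$. Its value at $L_aR_b$ is therefore $s^2\tau(a)\tau(b)$. Choose a nonzero projection $p\in\N$ for which every $S_iC_p$ is tame. Then
$$\sum_i\Tr(S_iC_pT_i)=s^2\tau(p)^2\ne0.$$
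By Theorem~\ref{th: embed}, and since $\M\cong\M^{op}$, we may regard $\M$ as a subfactor of an amplification $\N^t$. Let $E$ be the conditional expectation onto $\M$. Note that $d(\N^t)$ is defined, since $\N^t$ is complemented in a finite direct sum of copies of $\N$.

Suppose that $L^2(\N^t)$ has right $\M$-dimension greater than an integer $k$. Then there are finitely many $y_i\in\N^t$ for which the support of the matrix $g:=(E(y_i^*y_j))$ has trace greater than $k$. So there is a matrix $z$ over $\M$ with $z^*gz=1_k$, and the elements $w_j:=\sum_iy_iz_{ij}$ satisfy $E(w_i^*w_j)=\delta_{ij}$. The map $(a_1,\dots,a_k)\mapsto\sum_jw_ja_j$ then embeds $k$ copies of $\M$ as a complemented subspace of $\N^t$. By Proposition~\ref{pr: dimension}, $k\le d(\N^t)$.

Hence $L^2(\N^t)$ is a right finite $\M$-$\M$-bimodule. By Theorem~\ref{th: rigid}, its space of central vectors, which is $L^2(\M'\cap\N^t)$, is finite dimensional and generates it. Thus $\N^t$ is generated by $\M$ and the finite dimensional algebra $\M'\cap\N^t$. Since $\N^t$ is a factor, this algebra is some $M_r$, and $\N^t\cong M_r(\M)$. So $\N$ is $*$-isomorphic to $\M^{r/t}$, and $r/t=s$ by Corollary~\ref{co: square}.
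\end{proof}

\begin{remark}
Is there a II$_1$ factor with separable predual that is not isomorphic to its square? We do not know. Passing to a countable subgraph does not produce one. For countable $I$, the algebra $\M_I$ is Connes embeddable \cite{Ca1} and has the weak* completely contractive approximation property \cite{Ca2}. So whenever $\M_I$ is of type II$_1$, it is isomorphic to $B(\ell^2)$ by \cite{Pi}.
\end{remark}

\end{document}
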